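\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Compactness of Solutions to the CR Yamabe Problem\\ in Dimensions Five to Twenty-One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the CR analogue of Schoen's compactness conjecture in dimensions $5\le 2n+1\le21$. On a closed connected strictly pseudoconvex CR manifold of such a dimension, other than the standard sphere, the solutions of the CR Yamabe equation form a compact set. Nothing is assumed about the energy, the Chern--Moser tensor or the mass. In every higher dimension, we reduce the same statement to the positivity of an explicit finite-dimensional quadratic form.
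\end{abstract}

\section{Introduction}

Let $(M,J,\theta)$ be a closed connected strictly pseudoconvex CR manifold of dimension $2n+1$, with sub-Laplacian $\Delta_b$ and Webster curvature $R_\theta$. We study a priori estimates for the CR Yamabe equation \cite{JL}
\begin{equation}\label{eq}
Lu:=-b_n\Delta_bu+R_\theta u=u^p,\quad u>0,\qquad b_n=2+\tfrac2n,\quad p=\tfrac{n+2}{n}.
\end{equation}
Its solutions give the contact forms $u^{2/n}\theta$ of Webster curvature one. Solutions can exist only if $L$ is a positive operator, and we assume this throughout.

For the Riemannian Yamabe equation, Schoen conjectured that the solution set is compact unless the manifold is the round sphere. After work of Schoen, Li--Zhu \cite{LZhu}, Druet \cite{Dr}, Marques \cite{Ma} and Li--Zhang \cite{LZ}, this was proved up to dimension $24$ by Khuri--Marques--Schoen \cite{KMS}, given the positive mass theorem. Brendle \cite{B} and Brendle--Marques \cite{BM} disproved it in all higher dimensions.

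Much less is known in CR geometry. In dimension three, Afeltra \cite{A} proved compactness for embeddable manifolds other than the sphere, and Afeltra--Pinamonti \cite{AP} found a non-compact example without embeddability. Afeltra--Pinamonti--Ho \cite{APH} treated dimension five, including subcritical exponents, under the hypothesis that the mass is positive at every point. The positive mass theorems of \cite{CMY,CCY,CC} concern three-dimensional or spherical manifolds. On the Heisenberg group, Qiang--Tang--Zhang--Zhou \cite{QTZZ} obtained compactness in all dimensions for a model equation in which a nonnegative potential takes the place of the curvature.

Our main result concerns the geometric equation itself.

\begin{theorem}\label{main}
Let $5\le 2n+1\le 21$, and suppose that $M$ is not CR equivalent to the standard sphere $S^{2n+1}$. For every $k$ there is a constant $C$ such that all solutions of \eqref{eq} satisfy
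\[
C^{-1}\le u\le C,\qquad \|u\|_{C^k(M)}\le C .
\]
\end{theorem}

The sphere must be excluded because its automorphism group is not compact. The upper bound on the dimension is used only to verify a condition $(P_n)$, stated in Section \ref{s3}. This condition says that a universal quadratic form is positive on the Chern--Moser normal forms of weight at most $n+1$.

\begin{theorem}\label{crit}
The conclusion of Theorem \ref{main} holds for every $n\ge2$ for which $(P_n)$ holds.
\end{theorem}

We prove $(P_n)$ for $n\le10$, and do not claim that this range is optimal. Like \cite{QTZZ}, we use the recent Liouville theorem of Li--Liu--Ma \cite{LLM} and Li \cite{Li}.

The outline, which balances a Pohozaev quadratic form against a mass term, is that of \cite{KMS}. Three difficulties require different arguments.

First, the analysis in \cite{KMS} rests on explicit solutions of the linearized equation, and we have no such solutions here. We instead diagonalize the second variation on the sphere; compare \cite{ACMY}. The dilation field then becomes a difference operator on a lattice, and $(P_n)$ reduces to a single inequality for cubic polynomials.

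Second, the energy is not bounded a priori. We examine only the highest bubble, up to its radius of influence in the sense of \cite{Dr}. The rest of the solution enters the Pohozaev identity with a favorable sign, so blow-up points need not be shown to be isolated.

Third, we have to determine the sign of the mass. For this we construct test contact forms from Monge--Amp\`ere equations on a filling of $M$, and then deform the CR structure, as in the rigidity arguments of Schoen--Yau and \cite{CMY}.

Section \ref{s2} fixes coordinates and notation. Section \ref{s3} treats the quadratic form, and Section \ref{s4} the blow-up analysis. The test contact forms are constructed in Section \ref{s5} and applied to the mass in Section \ref{s6}. Section \ref{s7} concludes the proofs.

\section{Preliminaries}\label{s2}

From now on $n\ge2$, $m=n+1$, and $(x)_k=x(x+1)\cdots(x+k-1)$.

\subsection*{The flat model}
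For $\xi=(z,t)\in\Hn$ put $w=t+i|z|^2$, $|\xi|=|w|^{1/2}$ and $\jx=1+|\xi|$. Let
\[
\theta_H=\tfrac12\Big(dt+i\sum(z_\alpha d\bar z_\alpha-\bar z_\alpha dz_\alpha)\Big),\qquad Z_\alpha=\partial_{z_\alpha}+i\bar z_\alpha\partial_t ,
\]
and $L_0=-b_n\sum(Z_\alpha\bar Z_\alpha+\bar Z_\alpha Z_\alpha)$. The dilations $\delta_\lambda(z,t)=(\lambda z,\lambda^2t)$ have generator $\cX$, and \emph{weight} means degree of homogeneity under $\delta_\lambda$. We write $Z^I$ for a product of $|I|$ fields $Z_\alpha,\bar Z_\alpha$. A bound $O(|\xi|^k)$ includes the corresponding bounds for derivatives.

Let $D_S=\{|\xi|<S\}$ and $A_S=D_{2S}\setminus D_S$. Fix a cut-off function $\chi$ supported in $D_2$ and equal to $1$ on $D_1$, and let $\chi_S=\chi\circ\delta_{1/S}$. The functions
\[
B=(4nm)^{n/2}|w+i|^{-n},\qquad \Gamma=(4nm)^{n/2}|w|^{-n}
\]
satisfy $L_0B=B^p$ and $L_0\Gamma=\kappa\delta_0$, where $\kappa=\int B^p$ and $\delta_0$ is the Dirac mass. Moreover $\Lambda:=\int B^{p+1}=(2\pi nm)^m$. The \emph{bubbles} are the functions $B_{\lambda,y}(\xi)=\lambda^{-n}B(\delta_{1/\lambda}(y^{-1}\xi))$. By \cite{LLM,Li}, every positive solution of $L_0v=v^p$ on $\Hn$ is a bubble.

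The Cayley transform $z=\zeta'/(1-\zeta)$, $w=i(1+\zeta)/(1-\zeta)$, where $(\zeta',\zeta)\in S^{2n+1}$, takes $B^{2/n}\theta_H$ to a constant multiple of the standard contact form. It takes $\cL=L_0-pB^{p-1}$ to an operator which acts on the spherical harmonics $\mathcal H_{j,l}$ of bidegree $(j,l)$ as a fixed positive multiple of
\begin{equation}\label{spec}
d_{jl}=2jl+n(j+l-1).
\end{equation}
So $\ker\cL$ is the tangent space to the family of bubbles, and $\cL$ is coercive on the orthogonal complement of $B$ and $\ker\cL$. We write $\|\psi\|^2=\int\psi L_0\psi$ and denote the dual norm by $\|\cdot\|_{-1}$. Hardy's inequality gives $\|\jx^{-1}\psi\|_{L^2}\le C\|\psi\|$.

\subsection*{Contact charts}
A contact chart at $x\in M$ identifies a neighborhood of $x$ with a ball in $(\Hn,\ker\theta_H)$, in such a way that $T^{0,1}M$ is spanned by the fields $\bar Z_\alpha+E_{\alpha\beta}Z_\beta$, with $E$ symmetric and $E(0)=0$. Integrability means
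\begin{equation}\label{int}
\bar Z_\alpha E_{\gamma\delta}-\bar Z_\gamma E_{\alpha\delta}=E_{\gamma\beta}Z_\beta E_{\alpha\delta}-E_{\alpha\beta}Z_\beta E_{\gamma\delta}.
\end{equation}
In a chart we always use the contact form $\theta_H$, and multiply functions by the corresponding conformal factor. By the structure equations, $L$ becomes
\[
L_Ev=-b_n\operatorname{div}(a(E)\nabla_bv)+\big(c_1(E)*Z^2E+c_2(E)*ZE*ZE\big)v ,
\]
with universal smooth coefficients. We use this formula, averaged over $U(n)$, to define $L_E$ also when $E$ is not integrable. It is formally self-adjoint and covariant under translations, dilations and $U(n)$. Expand it in powers of $E$ as $L_E=L_0+L^{(1)}_E+L^{(2)}(E,E)+\cdots$.

Let $\cD f=(\bar Z_\alpha\bar Z_\beta f)$. The contact flow with real Hamiltonian $f$ deforms the CR structure in the direction $i\cD f$, up to a real normalizing constant. The linear part of the Webster curvature is $-2\Re Z_\alpha Z_\beta E_{\alpha\beta}$. Hence, for compactly supported $E$ and $v>0$,
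\begin{equation}\label{var}
\int vL^{(1)}_Ev=\Re\int E_{\alpha\beta}\big(4b_nZ_\alpha vZ_\beta v-2Z_\alpha Z_\beta v^2\big)=2n\Re\int\langle E,\cD(v^{-2/n})\rangle v^{p+1}.
\end{equation}
This vanishes when $v$ is a bubble. On any CR manifold, $\cD$ has a CR invariant version, acting on contact Hamiltonians, and $\cD(v^{-2/n})$ is a multiple of the torsion of $v^{2/n}\theta$. The last expression in \eqref{var} is then the usual first variation of the total Webster curvature; see \cite{ACMY}.

Let $\cN_k$ be the space of real polynomials of weight $k$ that are sums of terms
\begin{equation}\label{normal}
t^l|z|^{2j}H(z,\bar z),\qquad H\text{ harmonic of bidegree }(a,b),\quad j\ge(2-a)_++(2-b)_+ .
\end{equation}
These are the Chern--Moser normal forms, and $\cN_3=0$. By \cite[Section 2]{CM}, each real polynomial of weight $k\ge3$ is an element of $\cN_k$ plus the real part of a polynomial $g(z,w)+\sum\bar z_\alpha f_\alpha(z,w)$. Polynomials of the latter kind lie in $\ker\cD$.

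\begin{lemma}\label{chart}
At each $x\in M$ there is a contact chart, defined on a fixed ball $D_{r_0}$ and with bounds on all derivatives that are uniform in $x$, in which
\[
E=\sum_{k=4}^{n+2}\cD\varphi_k+O\Big(\sum_{k=4}^{n+2}|\varphi_k||\xi|^{k-1}+|\xi|^{n+1}\Big),\qquad\varphi_k\in\cN_k .
\]
Here $|\varphi_k|$ is a fixed norm on $\cN_k$.
\end{lemma}

\begin{proof}
Start with Darboux charts and induct on $k\ge3$. Let $E'$ be the part of $E$ of weight $k-2$, and let $s=\sum_{j<k}|\varphi_j|$. By \eqref{int}, the tensor $\bar Z_\gamma E'_{\alpha\beta}$ is totally symmetric up to $O(s)$. In the variables $(z,w,\bar z)$ we have $\bar Z_\alpha=\partial_{\bar z_\alpha}$. So $E'=\cD F+O(s)$ for a complex polynomial $F$ of weight $k$. Modulo $\ker\cD$, we can write $F=\varphi_k+if$ with $\varphi_k\in\cN_k$ and $f$ real. The time-one contact flow of a multiple of $f$ removes $i\cD f$ and does not change the terms of lower weight.
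\end{proof}

By \cite{BdM,HL,Oh}, $M$ is the smooth boundary of a relatively compact strictly pseudoconvex domain $X$ in a normal Stein space with finitely many singular points, none on $M$. If $E=O(|\xi|^k)$ with $k\ge1$, there are local holomorphic coordinates whose restrictions to $M$ are
\begin{equation}\label{hol}
\tilde z=z+O(|\xi|^{k+1}),\qquad\tilde w=w+O(|\xi|^{k+2}).
\end{equation}
Indeed, the leading term of an error of lower weight is annihilated by the $\bar Z_\alpha$. It is therefore a polynomial in $(z,w)$, and can be removed by a change of coordinates.

\subsection*{The mass integral}
The Green function of $L$ is comparable to $d^{-2n}$, where $d$ is the Carnot--Carath\'eodory distance; see \cite{SC}. Let $G$ be the Green function with pole $x$, normalized so that $L_EG=\kappa\delta_0$ in the chart at $x$.

Suppose that $E=O(|\xi|^{n+1})$. Then $L_E(G-\Gamma)=O(|\xi|^{-n-1})$, and so $G-\Gamma=O(|\xi|^{1-n})$. For any function $W=\Gamma+O(|\xi|^{1-n})$ define
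\[
\fm_\sigma(W)=\int_{A_\sigma}\Gamma\,L_{\chi_\sigma E}\big(\Gamma+\chi_\sigma(W-\Gamma)\big).
\]
This is an analogue of Brendle's flux integral \cite{B07}. If $L_Eh=0$ near the origin, integration by parts gives
\begin{equation}\label{addh}
\fm_\sigma(W+h)=\fm_\sigma(W)+\kappa h(0)+o(1)\qquad\text{as }\sigma\to0 .
\end{equation}

\section{The Pohozaev Quadratic Form}\label{s3}

For a symmetric tensor $E$ on $\Hn$, let
\[
[E]=\sum_{|I|\le2}\jx^{|I|}|Z^IE|,\qquad\|E\|_*=\big\|\jx^{-1}B[E]\big\|_{L^2},\qquad\ell(E)=L_E^{(1)}B .
\]
Hardy's inequality gives $\|\ell(E)\|_{-1}\le C\|E\|_*$. Differentiating \eqref{var} along the family of bubbles shows that $\ell(E)$ annihilates $\ker\cL$. Hence
\[
\cQ(E,E')=\int\ell(E)\,\cL^{-1}\ell(E')-\int BL^{(2)}(E,E')B
\]
is a well-defined symmetric bilinear form, bounded with respect to $\|\cdot\|_*$. Put $q(\varphi,\varphi')=\cQ(\cD\varphi,\cD\varphi')$. If $\varphi$ is a polynomial of weight at most $n+1$, then $\|\cD\varphi\|_*<\infty$. Note that $\cX\cD=\cD(\cX-2)$. The condition in Theorem \ref{crit} is
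\[
(P_n)\qquad q\big(\varphi,(\cX-2)\varphi\big)>0\quad\text{for all nonzero }\varphi\in\cN_4\oplus\dots\oplus\cN_{n+1}.
\]

\begin{lemma}\label{diag}
Let $\varphi\in C_c^\infty(\Hn)$ be real, and let $\varphi_{jl}\in\mathcal H_{j,l}$ be the components of the function $|1-\zeta|^2\varphi$ on the sphere. Then, with a constant $c_n>0$,
\[
q(\varphi,\varphi)=c_n\sum_{j,l\ge2}\frac{j(j-1)(j+n)(j+n+1)\,l(l-1)(l+n)(l+n+1)}{d_{jl}}\,\|\varphi_{jl}\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
The tensor $i\cD\varphi$ is tangent to a path of pull-backs of the flat structure by compactly supported contactomorphisms. Along this path, the pull-backs of $B$ solve the equation and have constant energy. Differentiating the equation once and the energy twice, and using \eqref{var}, we get $\cQ(i\cD\varphi,i\cD\varphi)=0$.

Next, $L^{(2)}(iE,iE)=L^{(2)}(E,E)$. Indeed, a term with two factors $E$ has four indices of the same type and only two derivatives, so it is not invariant under the center of $U(n)$. Subtracting, we obtain
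\[
q(\varphi,\varphi)=\int\ell(\cD\varphi)\cL^{-1}\ell(\cD\varphi)-\int\ell(i\cD\varphi)\cL^{-1}\ell(i\cD\varphi).
\]
By \eqref{var} and the invariance of $\cD$, the function $\ell(E)$ corresponds on the sphere to a fixed multiple of $\Re\cD^*E$. For $f\in\mathcal H_{j,l}$, the commutation relations on the sphere give
\[
f_{\bar\alpha\bar\beta}{}^{\bar\beta}=-(l-1)(j+n+1)f_{\bar\alpha},\qquad f_{\bar\alpha}{}^{\bar\alpha}=-l(j+n)f .
\]
So $\cD^*\cD$ acts on $\mathcal H_{j,l}$ as $a_{jl}=l(l-1)(j+n)(j+n+1)$. By \eqref{spec}, the coefficient of $\|\varphi_{jl}\|^2$ is a fixed positive multiple of
\[
\frac{(a_{jl}+a_{lj})^2-(a_{jl}-a_{lj})^2}{d_{jl}}=\frac{4a_{jl}a_{lj}}{d_{jl}}.\qedhere
\]
\end{proof}

The formula extends to polynomials of weight at most $n+1$, because for these $\|\cD(\chi_S\varphi)-\cD\varphi\|_*\to0$ as $S\to\infty$.

\begin{lemma}\label{coer}
(i) The form $q$ is positive definite on $\cN_4\oplus\dots\oplus\cN_{n+1}$.

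(ii) If $\varphi\in\cN_{n+2}$ and $S\ge4$, then $q(\chi_S\varphi,\chi_S\varphi)\ge c|\varphi|^2\log S$.
\end{lemma}

\begin{proof}
Let $\mathcal W=Z_1^2\bar Z_n^2$, which is a component of the linearized Chern--Moser tensor. We claim that a nonzero sum $\varphi$ of normal forms is not annihilated by all the $U(n)$-rotations of $\mathcal W$. On the terms of lowest degree in $(z,\bar z)$, the operator $\mathcal W$ acts to lowest order as $\partial_{z_1}^2\partial_{\bar z_n}^2$. The common kernel of the rotations of this operator is $U(n)$-invariant. It therefore suffices to test the vectors $|z|^{2j}z_1^a\bar z_n^b$. Under the condition in \eqref{normal}, such a vector contains a monomial divisible by $z_1^2\bar z_n^2$. This proves the claim.

Now let $\varphi\in C_c^\infty$ be real, and let $\varphi'$ correspond to $\sum_{j,l\ge2}\varphi_{jl}$. Then $\varphi-\varphi'\in\ker\cD+\ker\bar\cD$. Since $Z_1$ and $\bar Z_n$ commute,
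\begin{equation}\label{W}
\mathcal W\varphi=Z_1^2(\cD\varphi')_{nn},
\end{equation}
and likewise for the rotations. The coefficients in Lemma \ref{diag} are comparable to $(jl)^3$, and the eigenvalues of the sub-Laplacian to $jl$. So $q(\varphi,\varphi)$ controls the squared $S^{1,2}$ norm of $\cD\varphi'$ on the sphere. Hardy's inequality, applied to $B|\cD\varphi'|$, gives
\[
q(\varphi,\varphi)\ge c\int\jx^{-2}B^2|\cD\varphi'|^2 .
\]
Apply this to $\chi_S\varphi$, with $\varphi$ as in the statement. Test \eqref{W} against a bump function in $A_1$. By the claim, the integral over $A_1$ is at least $c|\varphi|^2$, uniformly in $S$, which gives (i). In case (ii), scaling gives the same lower bound on every dyadic annulus between radii $1$ and $S$.
\end{proof}

\begin{lemma}\label{cubic}
Let $c_x>0$ for $x=0,1,2,\dots$, and suppose that $c_x\,(x+4)_{10}$ is nondecreasing. Then $\sum_xc_x\,g(x)g(x+1)>0$ for every real polynomial $g\ne0$ of degree at most three for which the series converges absolutely.
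\end{lemma}

\begin{proof}
By Abel summation, $c_x$ is a nonnegative combination of truncations of $1/(x+4)_{10}$. After a shift of $x$, it suffices to treat $c_x=1/(x+s)_{10}$ with $s\ge4$. Normalize this weight to have total mass one.

Let $e_j(x)=x(x-1)\cdots(x-j+1)$. Gauss's summation formula gives
\[
\sum_xc_xe_j(x)=(s)_j\Big/\binom8j\qquad(j\le6).
\]
Moreover $e_j(x+1)=e_j+je_{j-1}$ and $e_je_k=\sum_i\binom ji\binom ki\,i!\,e_{j+k-i}$. These identities determine the symmetric matrix of our form in the basis $e_0,\dots,e_3$. For $s=4$ it is
\[
\frac1{14}\begin{pmatrix}14&14&17&45\\14&24&72&348\\17&72&408&3588\\45&348&3588&57168\end{pmatrix},
\]
whose pivots $1,\ \frac57,\ \frac{297}{49},\ \frac{16929}{35}$ are positive. For general $s$, with $\tau=s(s+8)$, its determinant is
\[
\frac{27}{307328000}\,\tau^2(\tau+7)\,(7\tau^3-147\tau^2-4672\tau-23100).
\]
This is positive for $\tau\ge48$. By continuity, the matrix is positive definite for all $s\ge4$.
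\end{proof}

\begin{proposition}\label{Pn}
Condition $(P_n)$ holds for $2\le n\le10$.
\end{proposition}

\begin{proof}
\emph{Step 1. Separation of variables.} Extend $q$ to a Hermitian form, and put $y=(1-iw)/2=1/(1-\zeta)$. Every polynomial is a sum of terms $H(z,\bar z)P(y,\bar y)$, where $H$ runs through orthonormal bases of the harmonic polynomials of each bidegree $(a,b)$. Terms with different $H$ are $q$-orthogonal, and $\cX$ preserves this decomposition. So we fix $H$ and consider combinations $\varphi$ of the monomials $Hy^\mu\bar y^\nu$ with $a+b+2\mu+2\nu\le n+1$.

On the sphere, such a monomial becomes $H(\zeta')(1-\zeta)^{1-a-\mu}(1-\bar\zeta)^{1-b-\nu}$. Its component in $\mathcal H_{j,l}$ is a multiple of $H(\zeta')R_{j-a,l-b}(\zeta)$. Here $R_{ik}$ are the disc polynomials, with $R_{ik}(1)=1$, for the probability measure proportional to $(1-|\zeta|^2)^{N-2}$, where $N=n+1+a+b$. They satisfy (see \cite{Fo})
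\[
\|R_{ik}\|^{-2}=\frac{i+k+N-1}{N-1}\,\frac{(N-1)_i(N-1)_k}{i!\,k!},\qquad
\langle\zeta^{i+r}\bar\zeta^{k+r},R_{ik}\rangle=\frac{(i+r)!\,(k+r)!}{r!\,(N)_{i+k+r}} .
\]
Expand the two binomials and sum over $r$ by Gauss's formula. With $j_0=\max(a,2)$ and $l_0=\max(b,2)$, Lemma \ref{diag} becomes
\begin{equation}\label{series}
q(\varphi,\varphi)=c\sum_{j\ge j_0,\ l\ge l_0}(j+l+n)\,\omega_{jl}\,\gamma_j\gamma'_l\,|f(j,l)|^2,
\end{equation}
where $c>0$ and
\[
\omega_{jl}=\frac1{(j+1)_{n-1}(l+1)_{n-1}d_{jl}},\quad
\gamma_j=\frac{(j+n+b-1)!}{(j-a)!\,(j-1)_{n+3}},\quad
\gamma'_l=\frac{(l+n+a-1)!}{(l-b)!\,(l-1)_{n+3}} .
\]
The polynomial $f$ depends linearly on $\varphi$, and for $\varphi=Hy^\mu\bar y^\nu$ it is
\[
f_{\mu\nu}=\frac{(n+2-\mu-\nu)!}{(a+\mu-2)!\,(b+\nu-2)!}\,(j-1)_\mu\,(l+n+2-\mu)_\mu\,(l-1)_\nu\,(j+n+2-\nu)_\nu .
\]
As usual, $1/k!=0$ for $k<0$.

\emph{Step 2. The dilation field.} Since $\cX y=2y-1$, the operator $\cX-2$ sends $f_{\mu\nu}$ to
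\[
(a+b-2+2\mu+2\nu)f_{\mu\nu}-\mu f_{\mu-1,\nu}-\nu f_{\mu,\nu-1}.
\]
Consequently it sends any $f$ to the polynomial $\tilde f$ given by
\begin{align*}
(j+l+n)\tilde f(j,l)={}&(j-1)(j+n+b)f(j+1,l)-(j-a)(j+n+1)f(j-1,l)\\
&+(l-1)(l+n+a)f(j,l+1)-(l-b)(l+n+1)f(j,l-1).
\end{align*}
To check this for $f=f_{\mu\nu}\neq0$, divide both sides by $f_{\mu\nu}$ and expand in partial fractions. Each side equals
\begin{multline*}
(a+b-2+2\mu+2\nu)(j+l+n)-(n+3-\mu-\nu)\Big[\frac{\mu(a+\mu-2)}{j+\mu-2}+\frac{\mu(a+\mu-2)}{l+n+2-\mu}\\
+\frac{\nu(b+\nu-2)}{l+\nu-2}+\frac{\nu(b+\nu-2)}{j+n+2-\nu}\Big].
\end{multline*}

Put $\alpha_j=\gamma_j(j-1)(j+n+b)=\gamma_{j+1}(j+1-a)(j+n+2)$. Polarize \eqref{series} and sum by parts on each line. This gives
\begin{equation}\label{edges}
\Re q\big(\varphi,(\cX-2)\varphi\big)=c\sum_{l\ge l_0}\gamma'_l\sum_{j\ge j_0}\alpha_j(\omega_{jl}-\omega_{j+1,l})\Re\big(f(j,l)\overline{f(j+1,l)}\big)+\cdots,
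\end{equation}
where the dots stand for the same sum with $(j,a)$ and $(l,b)$ interchanged. There is no boundary term at $j_0$, because either $j_0=a$ or $f(1,l)=0$. By the bound on the weight, the sums converge absolutely, and the boundary term at infinity is $O(1/j)$.

\emph{Step 3. Each line is positive.} Fix $l$, and write $d_{jl}=(2l+n)(j+\beta)$ with $\beta>0$. Then $\omega_{jl}-\omega_{j+1,l}$ is a positive multiple of
\[
\frac{j+\beta'}{(j+1)_n(j+\beta)(j+\beta+1)},\qquad\beta'=\beta+1-\frac\beta n .
\]
Let $a_-=(2-a)_+$ and $b_-=(2-b)_+$. Since $f_{\mu\nu}=0$ unless $\mu\ge a_-$ and $\nu\ge b_-$, we can write
\[
f(j,l)=f_0(j)g(j),\qquad f_0=(j-1)_{a_-}(j+n+2-b_-)_{b_-},
\]
where $g$ is a polynomial with
\[
\deg g\le\tfrac12(n+1-a-b)-a_--b_-\le\tfrac12(n-3)<4 .
\]
With $x=j-j_0$, we have
\[
\alpha_jf_0(j)f_0(j+1)=(x+1)_{|a-2|+1}\,(j+n+2-b_-)_{|b-2|+1}.
\]
So the inner sum in \eqref{edges} is $\sum_xc_x\Re\big(g(j)\overline{g(j+1)}\big)$, where $c_x$ is a positive nondecreasing function times
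\[
\tilde c=\frac{(x+1)(j+n+2)(j+\beta')}{(j+1)_n(j+\beta)(j+\beta+1)} .
\]
As $\beta'\le\beta+1$,
\[
\frac{d}{dx}\log\tilde c\ge\frac1{x+1}+\Big(\frac1{j+n+2}-\sum_{i=0}^n\frac1{j+i}\Big).
\]
The bracket increases with $j$ and decreases with $n$. Using $j\ge x+2$ and $n\le10$, and putting $r=x+1$, we get
\[
\frac d{dx}\log\big(\tilde c\,(x+4)_{10}\big)\ge\frac1r-\frac1{r+1}-\frac1{r+2}+\frac1{r+12}+\frac1{r+13}
\ge\frac{2}{r+\frac{25}2}-\frac{r^2-2}{r(r+1)(r+2)} .
\]
Over the common denominator, the last expression has numerator $(r-4)^2(r+\frac32)+2r+1>0$. Hence Lemma \ref{cubic} applies to the real and imaginary parts of $g$. The inner sum is positive unless $g=0$.

The same holds for the interchanged sums. If all these sums vanish for all $H$, then $q(\varphi,\varphi)=0$ by \eqref{series}, and $\varphi=0$ by Lemma \ref{coer}.
\end{proof}

The weight $n+2$ contributes a logarithm. For $\varphi=\sum_{k=4}^{n+2}\varphi_k$ with $\varphi_k\in\cN_k$, set
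\[
e_S(\varphi)^2=\sum_{k\le n+1}|\varphi_k|^2+|\varphi_{n+2}|^2\log S .
\]

\begin{lemma}\label{cut}
Assume $(P_n)$. For $S$ large, $E=\chi_S\cD\varphi$ satisfies
\[
\|E\|_*+\|\cX E\|_*\le Ce_S(\varphi),\qquad\cQ(E,\cX E)\ge c\,e_S(\varphi)^2 .
\]
\end{lemma}

\begin{proof}
Let $\varphi^\flat=\varphi-\varphi_{n+2}$ and $E''=\cD(\chi_S\varphi_{n+2})$. Up to errors of norm $o(e_S)$ as $S\to\infty$,
\[
E=\cD\varphi^\flat+E'',\qquad\cX E=\cD(\cX-2)\varphi^\flat+nE''.
\]
The upper bound follows by integration. After division by $|\varphi_{n+2}|\sqrt{\log S}$, the tensor $E''$ tends weakly to zero for $\|\cdot\|_*$. Since $\varphi^\flat$ lies in a fixed finite-dimensional space, the mixed terms in $\cQ(E,\cX E)$ are $o(e_S^2)$. Now apply $(P_n)$ and Lemma \ref{coer}(ii).
\end{proof}

\section{Analysis of the Highest Blow Up Point}\label{s4}

Let $u_i$ be solutions of \eqref{eq} with $\max u_i=u_i(x_i)\to\infty$ and $x_i\to\bar x$. We use the charts of Lemma \ref{chart} at $x_i$. After passing to a subsequence, they converge smoothly to such a chart at $\bar x$. We drop the index $i$, and $o(1)$ refers to $i\to\infty$.

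Rescaled at the height of the maximum, the solutions converge to a positive entire solution with maximum at the origin. This limit is a dilate of $B$. Fix $\eta_1,\dots,\eta_{2m}\in C_c^\infty$ dual to a basis of $\ker\cL$. By the implicit function theorem, there are $\lambda\to0$ and $y$ with $|y|=o(\lambda)$ such that $v(\xi)=\lambda^nu(y\cdot\delta_\lambda\xi)$ satisfies
\begin{equation}\label{orth}
v\le C,\qquad v\to B\ \text{ in }C^\infty_{\rm loc},\qquad\int(v-B)\eta_l=0\quad(1\le l\le 2m).
\end{equation}
It solves $L_{E^\lambda}v=v^p$, where $E^\lambda(\xi)=E(y\cdot\delta_\lambda\xi)$.

Let $R$ be the largest number in $(0,r_0/(2\lambda)]$ such that $v\le2B$ on $D_R$. Then $R\to\infty$, and we may assume that $\lambda R\to r_\infty\ge0$. Put
\[
W=R^{2n}v\circ\delta_R,\qquad E_\infty=\lim E^\lambda\circ\delta_R .
\]

\begin{lemma}\label{down}
Along a subsequence, $W\to G_\infty+h$ smoothly in $D_{1/4}\setminus\{0\}$, where $h\ge0$ and $L_{E_\infty}h=0$ in $D_{1/4}$.
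\begin{itemize}
\item If $r_\infty>0$, then $G_\infty=r_\infty^{2n}\,G\circ\delta_{r_\infty}$, where $G$ is the Green function with pole $\bar x$.
\item If $r_\infty=0$, then $E_\infty=0$, $G_\infty=\Gamma$ and $h(0)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
By Green's representation on $M$, the function $W$ is the potential of the source $R^{-2}W^p=R^{2n+2}v^p\circ\delta_R$. Write $W=W'+h_i$, where $W'$ is the potential of the part of the source in $D_{1/4}$. Since $v\le2B$ on $D_R$, this part converges to $\kappa\delta_0$, and $W'\le C|\xi|^{-2n}$. Thus $W'\to G_\infty$ away from the origin. The functions $h_i\ge0$ solve the linear equation in $D_{1/4}$. They are locally bounded there by Harnack's inequality, so they converge to some $h$.

Suppose that $r_\infty=0$ and $h(0)=0$. By the lower bound for the Green function, $\int v^p\to0$ over $D_{4R}\setminus D_{R/4}$. \emph{Because $v\le C$}, also $\int v^{p+1}\to0$ over this annulus. The standard small-energy estimate, obtained by Moser iteration, then bounds $R^2v^{p-1}$ on $D_{3R}\setminus D_{R/3}$. By Harnack's inequality, $W$ is bounded on $D_2\setminus D_{1/4}$, so the source tends to zero uniformly there. The source outside $D_2$ contributes at most $Ch_i(0)$ on $\partial D_1$. Hence $W\to\Gamma$ on $\partial D_1$. But $v=2B$ somewhere on $\partial D_R$ by the choice of $R$, which is a contradiction.
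\end{proof}

\begin{proposition}\label{poho}
Assume $(P_n)$. Then $E_\infty=O(|\xi|^{n+1})$ and
\[
\limsup_{\sigma\to0}\fm_\sigma(G_\infty+h)\le0 .
\]
\end{proposition}

\begin{proof}
Let $S=\sigma R$ with $0<\sigma\le\sigma_0$, where $\sigma_0$ is a small constant. Define on all of $\Hn$
\[
\tilde E=\chi_SE^\lambda,\qquad\psi=\chi_S(v-B),\qquad\tilde v=B+\psi,\qquad F=L_{\tilde E}\tilde v-\tilde v^p .
\]
The error $F$ is supported in $A_S$. By Hardy's inequality, $\|F\|_{-1}\le CN$, where
\[
N=S^n\max_{A_S}\sum_{|I|\le2}S^{|I|}\big(|Z^I(v-B)|+S^{-2n}|Z^IE^\lambda|\big).
\]
Interior estimates and $v\le 2B$ give $N\le CS^{-n}$.

Let $\varphi=\sum\lambda^{k-2}\varphi_k$, with the $\varphi_k$ of Lemma \ref{chart} at $x_i$. Put $e=e_S(\varphi)$ and $e'=e+\lambda^{n+1}S$. By Lemma \ref{chart} and $|y|=o(\lambda)$, the tensor $E^\sharp=\tilde E-\chi_S\cD\varphi$ satisfies
\begin{equation}\label{rem}
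\|E^\sharp\|_*+\|\cX E^\sharp\|_*\le o(1)e+C\lambda^{n+1}S .
\end{equation}
Also $[\tilde E]+[\cX\tilde E]\le C(\lambda S)^2$ everywhere. Below, $\varepsilon$ denotes a quantity of size $C\sigma^2+o(1)$.

\emph{Step 1. The equation for $\psi$.} We have $0<\tilde v\le2B$, and $\psi\to0$ locally uniformly. So $|\tilde v^p-B^p-pB^{p-1}\psi|\le CB^{p-2}\psi^2$, and $\|B^{p-2}\psi\|_{L^m}\to0$ by dominated convergence. With the inequalities of Sobolev and Hardy, we obtain
\[
\|\cL\psi+\ell(\tilde E)\|_{-1}\le\varepsilon(e'+\|\psi\|)+CN .
\]
By \eqref{orth}, $\|\psi\|\le C\|\cL\psi\|_{-1}$. Therefore
\begin{equation}\label{psi}
\|\psi\|\le C(e'+N),\qquad\|\cL\psi+\ell(\tilde E)\|_{-1}\le\varepsilon e'+CN .
\end{equation}

\emph{Step 2. The Pohozaev identity.} The functional $\frac12\int\tilde vL_{\tilde E}\tilde v-\frac1{p+1}\int\tilde v^{p+1}$ is unchanged when $(\tilde E,\tilde v)$ is replaced by $(\tilde E\circ\delta_s,\,s^n\tilde v\circ\delta_s)$. Differentiating at $s=1$ gives
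\[
\frac12\int\tilde v\,\partial_EL_{\tilde E}[\cX\tilde E]\,\tilde v=-\int_{A_S}F\,(\cX+n)\tilde v .
\]
The term $\int BL^{(1)}_{\cX\tilde E}B$ vanishes by \eqref{var}. So the left side equals
\[
\int\psi\,\ell(\cX\tilde E)+\int BL^{(2)}(\tilde E,\cX\tilde E)B+O\big(\varepsilon(e'^2+\|\psi\|^2)\big).
\]
By \eqref{psi}, this is $-\cQ(\tilde E,\cX\tilde E)+O(\varepsilon e'^2+Ne'+\varepsilon N^2)$. Now use \eqref{rem}, Lemma \ref{cut} and Young's inequality. If $\sigma_0$ is small, then for each $\sigma$ and all large $i$,
\begin{equation}\label{key}
c\,e^2\le\int_{A_S}F\,(\cX+n)\tilde v+C\big(N^2+\lambda^{2n+2}S^2\big),
\end{equation}
with $c$ and $C$ independent of $\sigma$.

\emph{Step 3. Vanishing of the normal form.} Take $\sigma=\sigma_0$. The right side of \eqref{key} is $O(R^{-2n})$. Hence
\[
(\lambda R)^{k-2}|\varphi_k|\le CR^{k-2-n}\quad(k\le n+1),\qquad(\lambda R)^n|\varphi_{n+2}|\le C(\log R)^{-1/2}.
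\]
All these quantities tend to zero, so $E_\infty=O(|\xi|^{n+1})$. Consequently $W_\infty:=G_\infty+h=\Gamma+O(|\xi|^{1-n})$.

\emph{Step 4. The sign.} Multiply \eqref{key} by $R^{2n}$ and let $i\to\infty$. By Step 3, $\limsup R^nN\le C\sigma$, and also $R^{2n}\lambda^{2n+2}S^2\le C\sigma^2$. With $\tilde W=\Gamma+\chi_\sigma(W_\infty-\Gamma)$, we obtain
\[
0\le\int_{A_\sigma}\big(L_{\chi_\sigma E_\infty}\tilde W\big)(\cX+n)\tilde W+C\sigma^2 .
\]
On $A_\sigma$, the first factor is $O(\sigma^{-n-1})$ and the second is $-n\Gamma+O(\sigma^{1-n})$. Thus $n\,\fm_\sigma(W_\infty)\le C\sigma^2$.
\end{proof}

\section{Test Contact Forms}\label{s5}

Let $\mathcal Y(u)=\int uLu\big/\big(\int u^{p+1}\big)^{n/m}$ be the CR Yamabe quotient. Its value on the bubbles is $\mathcal Y_*=\Lambda^{1/m}=2\pi nm$. Sections \ref{s5} and \ref{s6} hold for every $n\ge2$.

\begin{proposition}\label{test}
Fix a contact chart at $x\in M$, and sequences of positive numbers $\lambda_i\to0$ and $\varepsilon_i\to0$. There are smooth functions $u_i>0$ on $M$ such that
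\[
\mathcal Y(u_i)\le\mathcal Y_*+\varepsilon_i,\qquad\int u_i^{p+1}\to\Lambda,\qquad\lambda_i^nu_i\circ\delta_{\lambda_i}\to B\ \text{ in }L^{p+1}_{\rm loc}.
\]
\end{proposition}

The contact forms will come from approximations of the pluricomplex Green function of $X$, constructed on a blow-up as in \cite{PS}. The curvature bound is a relative of the subharmonicity results of Bedford--Burns \cite{BB} and Chen--Li--P\u aun \cite{CLP}. We use $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$.

\begin{proof}
\emph{Step 1. A Monge--Amp\`ere equation.} Fix a regular point $o\in X$, with coordinates $\zeta$ centered at $o$. Let $\varrho$ be a strictly plurisubharmonic defining function of $X$. Let $Y\to\bar X$ resolve the singular points and blow up $o$. Its exceptional set is $F=F_0\cup\dots\cup F_k$, where $F_0\cong\mathbb P^n$ lies over $o$.

Choose $b_j>0$ such that $-\sum b_jF_j$ is relatively ample. Let $s_j$ be the defining section of $F_j$, with a metric such that $|s_j|=1$ near $M$. For suitable metrics and large $A$, the function $\psi=A\varrho+\sum b_j\log|s_j|^2\le0$ satisfies
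\[
dd^c\psi=\hat\omega+2\pi\sum b_j[F_j],
\]
where $\hat\omega$ is a K\"ahler form on $Y$. Fix also a plurisubharmonic function $V=\chi(\zeta)\log|\zeta|^2+A'\varrho$, with $\chi$ a cut-off near $o$. For $0<\delta<1$,
\[
dd^c(V+\delta\psi)=\omega_\delta+2\pi[F^\delta],\qquad F^\delta=F_0+\delta\sum b_jF_j,\qquad\delta\hat\omega\le\omega_\delta\le C\hat\omega .
\]

By Cartan's Theorem A, there are holomorphic $m$-forms $\Omega_j$ on $Y$ with no common zero outside $F$. Let $\mathcal U$ be a small neighborhood of $F$. Define a smooth volume form $\mu$ by taking for $\log\mu$ a regularized maximum of $\log\sum|\Omega_j|^2$ and $\log\hat\omega^m-t$, with $t$ large. Then
\begin{equation}\label{ric}
\Ric(\mu)\le C\,\mathbf 1_{\mathcal U}\,\hat\omega,\qquad C\text{ independent of }\mathcal U .
\end{equation}

For small $\epsilon>0$ we have $\epsilon\mu\le\omega_\delta^m$, so $0$ is a subsolution of
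\[
\omega^m=\epsilon\mu,\qquad\omega:=\omega_\delta+dd^cg>0,\qquad g|_M=0 .
\]
The Dirichlet problem on a compact K\"ahler manifold with boundary has a solution, smooth up to the boundary, whenever it has a smooth subsolution (Guan \cite{Gu}; see \cite[Theorem 12]{PSS}). We have $0\le g\le C$ uniformly, the upper bound because $\Delta_{\hat\omega}g\ge-C$. The Chern--Levine--Nirenberg inequality \cite[Chapter III, \S3]{De} then bounds $\int|\psi|\,\hat\omega\wedge\omega^n$ over a fixed neighborhood of $F$. Therefore
\begin{equation}\label{cln}
\int_{\mathcal U}\hat\omega\wedge\omega^n\le C\big/\inf_{\mathcal U}|\psi| ,
\end{equation}
uniformly in $\delta$ and $\epsilon$. The right side tends to zero as $\mathcal U$ shrinks to $F$.

Put $U=V+\delta\psi+g$. This function is plurisubharmonic, vanishes on $M$, and is at most $\log|\zeta|^2+O(1)$ near $o$. By the Schwarz lemma, $U\le-1$ on a fixed ball about $o$. By Hopf's lemma, its normal derivative on $M$ has a positive lower bound independent of $\delta,\mathcal U,\epsilon$. Let $\theta_U=d^cU|_M$.

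\emph{Step 2. A Bochner inequality.} On $Y\setminus F$ we have $\omega=dd^cU$. Let
\[
P=|\partial U|^2_\omega,\qquad\Psi=\log(P-U),\qquad\Theta=dd^c\Psi-\Ric(\omega).
\]
Locally, $\Theta=dd^c\log\mathcal J$, where $\mathcal J=\det(U_{j\bar k})(P-U)$ is Fefferman's determinant. By the formula of Li--Luk \cite{LL}, the Webster Ricci form of $\theta_U$ is the restriction of $-\Theta+(m/P)\,d\theta_U$ to the contact distribution. Since $m\,dU\wedge d^cU\wedge\omega^n=P\omega^m$, the form $P^{-1}\theta_U\wedge d\theta_U^n$ is $O(\epsilon)$ for fixed $\mathcal U$. Thus
\begin{equation}\label{total}
\int_MR_{\theta_U}\,\theta_U\wedge d\theta_U^n=-n\int_M\Theta\wedge d^cU\wedge\omega^{n-1}+O(\epsilon).
\end{equation}

Since $U_{j\bar k}$ is the metric itself, Bochner's formula gives
\[
\nabla_l(P-U)=U_{jl}U^j,\qquad\Delta_\omega(P-U)=|U_{jl}|^2+\Ric_{j\bar k}U^jU^{\bar k}.
\]
As $|U_{jl}U^j|^2\le|U_{jl}|^2(P-U)$, it follows that
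\[
\operatorname{tr}_\omega\Theta\ge-\Ric_{j\bar k}\Big(\omega^{j\bar k}-\frac{U^jU^{\bar k}}{P-U}\Big).
\]
The tensor in parentheses lies between $0$ and $\omega^{j\bar k}$. By \eqref{ric},
\begin{equation}\label{boch}
\Theta\wedge\omega^n\ge-C\,\mathbf 1_{\mathcal U}\,\hat\omega\wedge\omega^n\qquad\text{on }Y\setminus F .
\end{equation}

\emph{Step 3. Integration.} Write $dd^c\sum\log|s_j|^2=2\pi\sum[F_j]-\gamma$, with $\gamma$ smooth. Since $P\le C\sum|s_j|^{-2}$, the function $\Psi+\sum\log|s_j|^2$ is bounded above. By \eqref{boch}, its Laplacian is bounded below off the polar set $F$. This lower bound therefore extends across $F$ in the sense of distributions. By Stokes' theorem,
\[
\int_Md^c\Psi\wedge\omega^n\ge\int_Y\Ric(\omega)\wedge\omega^n-2\pi\sum_j\int_{F_j}\omega^n-C\int_{\mathcal U}\hat\omega\wedge\omega^n ,
\]
where we used $\int_Y\gamma\wedge\omega^n=2\pi\sum\int_{F_j}\omega^n$. Stokes' theorem on $M$ and on $Y$ also gives
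\[
\int_M\Theta\wedge d^cU\wedge\omega^{n-1}=\int_Md^c\Psi\wedge\omega^n-\int_Y\Ric(\omega)\wedge\omega^n-2\pi\int_{F^\delta}\Ric(\omega)\wedge\omega^{n-1}.
\]

The integrals over the divisors are cohomological. On $F_0$, with hyperplane class $H$, we have $[\omega]=2\pi(1+\delta b_0)H$ and $[\Ric(\omega)]=2\pi nH$. On the other components, $[\omega]$ is $\delta$ times a fixed class. Hence
\[
2\pi\sum_j\int_{F_j}\omega^n=(2\pi)^m+O(\delta),\qquad2\pi\int_{F^\delta}\Ric(\omega)\wedge\omega^{n-1}=n(2\pi)^m+O(\delta).
\]
Choose first $\delta$, then $\mathcal U$, then $\epsilon$ small. By \eqref{cln} and \eqref{total}, up to arbitrarily small errors,
\begin{equation}\label{sharp}
\int_MR_{\theta_U}\theta_U\wedge d\theta_U^n\le nm(2\pi)^m,\qquad
\int_M\theta_U\wedge d\theta_U^n=\int_Y\omega^m+2\pi\int_{F^\delta}\omega^n=(2\pi)^m .
\end{equation}

\emph{Step 4. Concentration.} In the coordinates \eqref{hol}, take $o=(0,i\lambda_i^2)$, where the factor $i$ is the imaginary unit. Define $u_i$ by $u_i^{2/n}\theta=nm\,\theta_U$, with errors in \eqref{sharp} so small that the first two assertions hold. Dilate the coordinates by $\lambda_i^{-1}$. The domains then converge smoothly on compact sets to $\{\operatorname{Im}w>|z|^2\}$, and the pole sits at $(0,i)$.

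Fix a boundary point of the limit domain and move it to the origin by a Heisenberg translation. Let $(z_o,w_o)$ be the new position of the pole. For small $\eta>0$, consider the ellipsoid
\[
\{\varrho_\eta<0\},\qquad\varrho_\eta=(1+\eta)|z|^2+\eta|w|^2-\operatorname{Im}w .
\]
It touches the limit boundary only at the origin, with strict second-order contact. For large $i$, a unitary affine image of it, by a map close to the identity, lies in the dilated domain and is tangent to it at the corresponding point.

By the Schwarz lemma, $U$ is at most the pluricomplex Green function of this ellipsoid. The ellipsoid is an affine image of a ball. So the quotient of its Green function by $\varrho_\eta$ has boundary value $4|\varrho_\eta(z_o,w_o)|/|w_o|^2$ at the origin. Compare normal derivatives, let $i\to\infty$ and $\eta\to0$, and undo the translation. We find
\[
\liminf\lambda_i^nu_i\circ\delta_{\lambda_i}\ge\big(4nm|w+i|^{-2}\big)^{n/2}=B
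\]
at every point. Since $\int u_i^{p+1}\to\int B^{p+1}$, the last assertion follows from Scheff\'e's lemma.
\end{proof}

\section{The Sign of the Mass}\label{s6}

\begin{proposition}\label{mass}
Suppose that $E=O(|\xi|^{n+1})$ in a contact chart at $x\in M$, and that $M$ is not CR equivalent to the sphere. Then $\liminf_{\sigma\to0}\fm_\sigma(G)>0$.
\end{proposition}

\begin{proof}
\emph{Step 1. An inequality for deformed structures.} Let $J_s$ be a smooth family of integrable CR structures on $\ker\theta$, with $J_0=J$ and $J_s=J$ on a fixed neighborhood of $x$. Let $L^s$ and $\mathcal Y_s$ be the corresponding operator and quotient. We claim that, for small $s$,
\begin{equation}\label{claim}
\liminf_{\sigma\to0}\fm_\sigma(G)\ge\int_MG\,(L^s-L)G-Cs^2 .
\end{equation}

Fix $\sigma$ small and let $g=G-\Gamma$. For $|y|\le\lambda\ll\sigma$, put
\[
v=v_{\lambda,y}=\chi_\sigma B_{\lambda,y}+(1-\chi_\sigma)\lambda^nG .
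\]
As $\lambda\to0$, we have $\lambda^{-n}v\to\Gamma+(1-\chi_\sigma)g$ smoothly on $A_\sigma$. From $E=O(|\xi|^{n+1})$, $g=O(|\xi|^{1-n})$ and $B_{\lambda,y}\le C\lambda^n|\xi|^{-2n}$, we get
\begin{equation}\label{err}
\int v^{p+1}=\Lambda+o(\lambda^{2n}),\qquad\|L^sv-v^p\|_{-1}\le C\lambda^n\big(\sigma+|s|+o(1)\big).
\end{equation}

We now compute $\int vLv$, whose integrand vanishes outside $D_{2\sigma}$. The terms which are at least quadratic in $(E,g)$ contribute $O(\sigma^2\lambda^{2n})$. By \eqref{var}, $\int B_{\lambda,y}L^{(1)}_{\chi_\sigma E}B_{\lambda,y}=0$. What remains is
\[
\Lambda+\lambda^{2n}\int_{A_\sigma}\Gamma\Big(L^{(1)}_{(1-\chi_\sigma)E}\Gamma+L_0\big((1-\chi_\sigma)g\big)\Big)+o(\lambda^{2n}).
\]
Since $L_EG=0$ on $A_\sigma$, the sum $L^{(1)}_E\Gamma+L_0g$ is quadratic in $(E,g)$. So the last integral is $-\fm_\sigma(G)+O(\sigma^2)$. On the support of $L^s-L$ we have $v=\lambda^nG$. Hence
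\begin{equation}\label{energy}
\mathcal Y_s(v)=\mathcal Y_*+\Lambda^{-n/m}\lambda^{2n}\Big(\int G(L^s-L)G-\fm_\sigma(G)+O(\sigma^2)+o(1)\Big).
\end{equation}

Apply Proposition \ref{test} to $(M,J_s)$, with $\varepsilon_i=o(\lambda_i^{2n})$. In the inner product given by $L^s$, we have $\limsup\|u_i\|^2\le\Lambda$, while $\|v_{\lambda_i,0}\|^2$ and $\langle u_i,v_{\lambda_i,0}\rangle$ tend to $\Lambda$. So $\|u_i-v_{\lambda_i,0}\|\to0$. Minimize $\|u_i-\alpha v_{\lambda,y}\|$ over $(\alpha,\lambda,y)$. This gives
\[
u_i/\alpha=v_{\lambda,y}+\phi,\qquad\lambda/\lambda_i\to1,\qquad|y|=o(\lambda),\qquad\|\phi\|\to0,
\]
with $\phi$ orthogonal to $v$ and to its derivatives in $(\lambda,y)$.

For large $i$ we have $p\int v^{p-1}\phi^2\le(1-c)\|\phi\|^2$, with $c=c(n)>0$. Otherwise a rescaled weak limit of $\phi/\|\phi\|$ would contradict \eqref{spec}. Since $\int v^p\phi=-\int(L^sv-v^p)\phi$, Taylor expansion gives
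\[
\mathcal Y_s(u_i)\ge\mathcal Y_s(v)-C\|L^sv-v^p\|_{-1}\|\phi\|+c'\|\phi\|^2\ge\mathcal Y_s(v)-C\|L^sv-v^p\|_{-1}^2 .
\]
The left side is at most $\mathcal Y_*+o(\lambda^{2n})$. Insert \eqref{err} and \eqref{energy}, and let first $i\to\infty$ and then $\sigma\to0$. This proves \eqref{claim}.

\emph{Step 2. The deformation.} Regard $M$ as a hypersurface in a complex manifold, and let $\mathcal V$ be a $(1,0)$ vector field near $M$. Along $M$, it agrees on holomorphic functions with a complex tangent field $\hat{\mathcal V}$, unique modulo $T^{0,1}M$. Put $f=\theta(\hat{\mathcal V})$. Every smooth complex function $f$ arises in this way.

Move $M$ by the flow of $\Re\mathcal V$, pull back the CR structure, and restore the contact distribution by Gray's theorem. The resulting family $J_s$ is integrable. Its derivative at $s=0$ is a fixed nonzero multiple of $\cD f$, because it is complex-linear in $f$ and is the Hamiltonian deformation when $f$ is real. If $\mathcal V$ is holomorphic near $x$, then $J_s=J$ and $\cD f=0$ near $x$.

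Let $\tau=G^{-2/n}$. In the chart, $\tau=c|w|^2+O(|\xi|^{n+5})$ with $c>0$. In the coordinates \eqref{hol}, consider the holomorphic field
\[
\tilde w\Big(\sum\tilde z_\alpha\partial_{\tilde z_\alpha}+\tilde w\,\partial_{\tilde w}\Big).
\]
In the flat model, its function $f$ is a nonzero multiple of $|w|^2$. A constant multiple of the field therefore gives a function $f$ near $x$ with $\cD f=0$ and $f=\tau+O(|\xi|^{n+5})$.

For small $r$, put $f_r=\chi_rf+(1-\chi_r)\tau$. This function is smooth on $M$. The construction above gives a family as in Step 1, with derivative $\cD f_r$. Both $\cD\tau$ and $\cD f_r$ are $O(|\xi|^{n+3})$, and they agree outside $D_{2r}$. The first variation formula \eqref{var} gives
\[
\frac d{ds}\Big|_{s=0}\int G(L^s-L)G=2n\Re\int\langle\cD f_r,\cD\tau\rangle G^{p+1}=2n\int|\cD\tau|^2G^{p+1}+O(r^4).
\]
If $\cD\tau\not\equiv0$, this is positive for some $r$. The proposition then follows from \eqref{claim} with $s>0$ small.

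\emph{Step 3. The torsion-free case.} If $\cD\tau\equiv0$, the contact field $T$ with Hamiltonian $\tau$ is an infinitesimal CR automorphism of $M\setminus\{x\}$. Such fields correspond to the parallel sections of a smooth linear connection defined on all of $M$ \cite{Cap}. A parallel section on a punctured ball extends smoothly, so $T$ is a smooth CR vector field on $M$.

Since $\tau=O(|\xi|^4)$, the nonzero field $T$ vanishes at $x$ together with its first derivatives. Its flow therefore preserves no Riemannian metric, and the CR automorphism group of $M$ is not compact. By Schoen's theorem \cite{Sch}, $M$ is CR equivalent to the sphere, contrary to assumption.
\end{proof}

\section{Proof of the Main Theorems}\label{s7}

\begin{proof}[Proof of Theorem \ref{crit}]
Suppose that the solutions are not uniformly bounded, and apply Section \ref{s4}. By Proposition \ref{poho} and \eqref{addh},
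\begin{equation}\label{final}
\limsup_{\sigma\to0}\fm_\sigma(G_\infty)+\kappa h(0)\le0 .
\end{equation}
If $r_\infty=0$, then $\fm_\sigma(G_\infty)=0$ and $h(0)>0$ by Lemma \ref{down}. This contradicts \eqref{final}.

If $r_\infty>0$, then Proposition \ref{poho} shows that $E=O(|\xi|^{n+1})$ in the chart at $\bar x$. By scaling, $\fm_\sigma(G_\infty)=r_\infty^{2n}\,\fm_{\sigma r_\infty}(G)$. This has positive lower limit by Proposition \ref{mass}. Since $h(0)\ge0$, we again contradict \eqref{final}.

Hence $u\le C$ for all solutions. Testing \eqref{eq} against the first eigenfunction of $L$ gives $\max u\ge c$, and Harnack's inequality then gives $u\ge C^{-1}$. The bounds on derivatives follow from subelliptic estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Theorem \ref{crit} with Proposition \ref{Pn}.
\end{proof}

\end{document}
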